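\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H^1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\newcommand{\step}[2]{\smallskip\noindent\emph{Step #1. #2}}

\begin{document}
\title[Saddle solutions and higher junctions]{On saddle solutions and higher junctions on the plane without symmetry hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct entire junction solutions of the Allen--Cahn system
\[
\Delta u-W_u(u)=0,\qquad u:\R^2\to\R^m,
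\]
that need be neither minimizing nor symmetric. A balanced cone is shown to be the blow-down of a solution whenever the set of shorter partitions has nontrivial topology and no other stationary network has the same ends. For a double-well potential with finitely many connections this gives saddle solutions of every angle outside a countable set. For every prime power $N\ge3$ it gives regular $N$-junctions for a dense set of potentials with cyclic surface tensions. The proof combines a min-max scheme on large disks with an energy estimate, sharp up to a constant, that confines the junction to a bounded region.
\end{abstract}
\maketitle

\section{Introduction}
We study bounded entire solutions of
\begin{equation}\label{eq}
\Delta u-W_u(u)=0,\qquad u:\R^2\to\R^m,
\end{equation}
in which several phases meet at a junction. The junction is not required to minimize length, and no symmetry is imposed on $W$ or on $u$. Throughout we assume the following.
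\begin{enumerate}
\item[(H1).] $W\in C^2(\R^m;[0,\infty))$, the set of wells $A=\{W=0\}$ is finite and has at least two points, $W_{uu}$ is positive definite on $A$, and $W_u(u)\cdot u>0$ for $|u|\ge M$.
\item[(H2).] The \emph{surface tensions} $\sigma(a,b)$, that is, the distances in the metric $\sqrt{2W}\,|du|$, satisfy $\sigma(a,b)<\sigma(a,a')+\sigma(a',b)$ for distinct $a,a',b\in A$.
\end{enumerate}
The energy associated with \eqref{eq} is
\[
J(u,\Omega)=\int_\Omega e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+W(u).
\]
A \emph{connection} is a nonconstant solution of $U''=W_u(U)$ on $\R$ with limits in $A$, possibly equal, at $\pm\infty$. Its \emph{action} is $\int_\R(\frac12|U'|^2+W(U))$. Connections approach their limits exponentially, and their actions are bounded away from zero. Any two distinct wells $a,b$ are joined by a \emph{minimizing} connection, of action $\sigma(a,b)$; see \cite{AFS,ZS}.

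\begin{definition}
Let $\tau_1,\dots,\tau_N$, $N\ge3$, be distinct unit vectors in counterclockwise order, $\Gamma$ the union of the rays they generate, and $D_k$ the open sector between $\tau_{k-1}$ and $\tau_k$. Indices are cyclic. Let $b_k\in A$, $b_k\ne b_{k+1}$, and put
\[
\sigma_k=\sigma(b_k,b_{k+1}),\qquad \Sigma=\sum_k\sigma_k,\qquad w_0=\sum_kb_k\mathbf 1_{D_k}.
\]
We call $w_0$ a \emph{balanced cone} if $\sum_k\sigma_k\tau_k=0$. It is \emph{realized} if \eqref{eq} has a bounded entire solution such that $J(u,B_R)/R\to\Sigma$ as $R\to\infty$, and $u(x)\to b_k$ exponentially as $|x|\to\infty$ in every closed subsector of $D_k$.
\end{definition}

Our first two results concern the cross and the regular $N$-junction.

\begin{theorem}\label{saddle}
Suppose that all surface tensions equal $\sigma$, which is automatic for two wells. Let $w_0$ be a cone formed by two lines, with $D_1$ and $D_3$ of opening $\varphi\in(0,\pi)$. Assume that $\varphi<2\pi/3$ if $b_2\neq b_4$, and that $\varphi>\pi/3$ if $b_1\ne b_3$.
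\begin{enumerate}
\item[a.] If the set of actions has no accumulation point below $2\sigma$, then $w_0$ is realized for all but countably many such $\varphi$.
\item[b.] If every connection of action less than $2\sigma$ is minimizing, then $w_0$ is realized for all such $\varphi$, except possibly $\pi/3$ and $2\pi/3$ when there are more than two wells.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Njunction}
Let $N\ge3$ be a prime power and let $W$ have $N$ wells $a_i$, $i\in\mathbb Z_N$. Suppose that the tensions are \emph{cyclic}: $\sigma(a_i,a_j)$ depends only on $i-j$. Put $\sigma=\sigma(a_0,a_1)$. Suppose that the actions below $N\sigma/2$ take finitely many distinct values $\sigma,\alpha_1\sigma,\dots,\alpha_n\sigma$, and that one of the following holds.
\begin{enumerate}
\item[a.] The $\alpha_i$ are algebraically independent over $\mathbb Q$, and only connections between consecutive wells have action $\sigma$.
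\item[b.] $N=5$ and $n=0$.
\end{enumerate}
Then the cone with $N$ equal sectors and $b_k=a_k$ is realized.
\end{theorem}

The conditions on the actions can be achieved by a small perturbation.

\begin{proposition}\label{dense}
In the $C^2_{loc}$ topology, the hypothesis of Theorem \ref{saddle}a holds on a dense set of potentials with equal tensions, and the hypotheses of Theorem \ref{Njunction}a hold on a dense set of potentials with cyclic tensions.
\end{proposition}

Both theorems follow from a general criterion. For $w\in BV_{loc}(\R^2;A)$ let $\mu_w$ be the measure $\sigma(w^-,w^+)\cH$ on the jump set of $w$. Let $\cP$ be the set of such $w$ that equal $w_0$ outside $B_1$, and set
\[
d(w,w')=|\{w\ne w'\}|,\qquad \cF(w)=\mu_w(\overline B_1)-\Sigma+d(w,w_0),
\]
\[
Y_\eta=\{w\in\cP:\ \cF(w)\le-\eta\}.
\]
The functional $\cF$ is lower semicontinuous, and $Y_\eta$ is compact in $L^2(B_1)$. A compact space is \emph{acyclic} if it is nonempty and its reduced \v Cech cohomology vanishes over every field.

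\begin{definition}
The cone $w_0$ is \emph{essential} if there are arbitrarily small $\eta>0$ for which $Y_\eta$ is not acyclic.
\end{definition}

This property depends on $W$ only through the tensions. Minimizing cones are essential, since for them $Y_\eta$ is empty. A disconnected $Y_\eta$ corresponds to a mountain pass.

\begin{definition}\label{network}
A \emph{network} is a triple $(S,\theta,w)$ with the following properties. The pair $(S,\theta)$ is a stationary rectifiable $1$-varifold in $\R^2$ with support $S$. The map $w\in BV_{loc}(\R^2;A)$ is locally constant off $S$. At $\cH$-a.e.\ point of $S$, the weight $\theta$ is the total action of a nonempty finite chain of connections leading from $w^-$ to $w^+$.

The network is \emph{asymptotic} to $w_0$ if the blow-downs of $\theta\cH|_S$ and of $w$ converge to $\mu_{w_0}$ and to $w_0$. The cone is \emph{nonresonant} if its translates are the only networks asymptotic to it.
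\end{definition}

\begin{theorem}\label{main}
Under {\rm(H1)} and {\rm(H2)}, every essential nonresonant balanced cone is realized.
\end{theorem}

No uniqueness or nondegeneracy of connections is assumed here. If some $Y_\eta$ with $\eta>0$ is nonempty, the solution is not minimizing, because its blow-down is not. This is always the case in Theorem \ref{saddle}, and it is the case in Theorem \ref{Njunction} when $\sigma(a_0,a_2)<2\sigma\cos(\pi/N)$. We make no claim about resonant cones, or about regular $N$-junctions when $N$ is not a prime power.

Junction solutions were first constructed in symmetry classes. Bronsard, Gui and Schatzman \cite{BGS} obtained the triple junction. General reflection groups are treated in \cite{AF,AFS}, and Fusco \cite{Fusco} obtained $N$-junctions under rotational symmetry alone. Alikakos and Geng \cite{AG} and, independently, Sandier and Sternberg \cite{SS} removed all symmetry for the triple junction. Its uniqueness and rigidity are studied in \cite{Geng1,Geng2,AFWY}. Minimizing four-junctions without symmetry were recently found in the plane by Alikakos, Fusco and Geng \cite{AFG}, and in $\R^3$ in \cite{3D}. These constructions produce minimizers, so they reach only minimizing cones. With equal tensions the only such junction in the plane is the triod. On the other hand, it was already noted in \cite{AF} that some of the equivariant solutions should be unstable under general perturbations. Minimization cannot remove the symmetry hypothesis for those.

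For the scalar equation with an even potential, the saddle solution is due to Dang, Fife and Peletier \cite{DFP}. Kowalczyk, Liu and Pacard \cite{KLP} obtained four-end solutions of every angle, and Gui, Liu and Wei \cite{GLW} gave a mountain pass construction. These works rely on the maximum principle. For systems, saddle solutions are known under symmetry hypotheses \cite{AFS,Soave}. We know of no earlier general existence theorem for nonminimizing junctions of systems without symmetry.

The proof of Theorem \ref{main} has three steps. The first transfers a nontrivial family in $Y_\eta$ to a penalized energy on $B_R$. This is in the spirit of Jerrard and Sternberg \cite{JS}, and it uses an interpolation of Almgren--Pitts type (compare \cite{Pitts,Dey}). The min-max level is nonincreasing in $R$, so the energy is at most $\Sigma R+O(1)$. Struwe's monotonicity trick \cite{Struwe} then gives critical points that are close to the cone at scale $R$.

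The second step describes limits at intermediate scales. Bethuel \cite{Bethuel} proved that the potential energy of solutions concentrates on a stationary varifold. We give a short proof of this that allows a small forcing term. In general the energy is not equipartitioned and the weights are not quantized \cite{Bethuel}. Here the sharp energy bound forces equipartition, and the limits are networks.

The third step localizes the junction. By nonresonance every intermediate limit is a translate of the cone, and an optimal choice of the center shows that the junction has bounded size.

To apply Theorem \ref{main}, we show that $Y_\eta$ is disconnected for the cross. For the $N$-junction, the symmetry of the tensions acts on $Y_\eta$ without fixed points, and P.~A.~Smith's theorem applies. Thus symmetry is used only in the sharp interface problem.

Section \ref{s2} collects preliminary facts. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the three steps. Section \ref{s6} contains the proofs of the three theorems, and the Appendix proves Proposition \ref{dense}.

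\section{Preliminaries}\label{s2}
We fix a balanced cone $w_0$. The letter $C$ denotes constants depending on $W$ and $w_0$, and $\xi^\perp$ is $\xi$ rotated by $\pi/2$. By balancing, every $D_k$ has opening less than $\pi$, and $\sigma_k<\Sigma/2$. Let $D_k'$ be the open middle third of $D_k$. Around a point other than the origin, $w_0$ changes value at most twice. Since $N\geq 3$, it follows that
\begin{equation}\label{center}
w_0(\xi+\cdot)=b_k\ \text{ a.e.\ on }D_k'\text{ near }0\text{ for all }k\quad\Longrightarrow\quad\xi=0.
\end{equation}

Choose $\delta_0>0$ so that the balls $B(a,2\delta_0)$, $a\in A$, are disjoint, lie in $B_M$, and $W$ is uniformly convex on each. By a radial interpolation outside $B_M$ we may assume that $W$ is a multiple of $|u|^2$ near infinity. This preserves (H1) and changes neither the tensions nor the connections. All the solutions below satisfy $|u|\le M$.

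Choose coordinates in which no $\tau_k$ is horizontal or vertical. Call $p\in\cP$ \emph{oblique} if $p=w_0$ outside a compact subset of $B_1$, and its jump set consists of finitely many segments and rays, none horizontal or vertical.

\begin{lemma}[\cite{Baldo,BCG}]\label{gamma}
{\rm(i)} Let $O$ be a disk, $t_j\to\infty$ and $J(u_j,t_jO)=O(t_j)$. Then a subsequence of $u_j(t_j\cdot)$ converges in $L^2(O)$ to some $w\in BV(O;A)$, and $\liminf t_j^{-1}J(u_j,t_jO')\ge\mu_w(O')$ for every open $O'\subset O$.

{\rm(ii)} For each $w\in\cP$ there are oblique $p_n\to w$ with $\cF(p_n)\to\cF(w)$, and hence $\mu_{p_n}\rightharpoonup\mu_w$.
\end{lemma}

Part (ii) is the density in energy of polygonal partitions. To keep the exterior values, first shrink $w$ slightly, and glue the approximation to $w_0$ along a polygon chosen by averaging. Horizontal and vertical edges are then removed by bending them slightly.

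Let $\{\chi_k\}$ be a smooth $0$-homogeneous partition of unity on $\R^2\setminus\{0\}$ in which $\chi_k=1$ near $\tau_k$, and $\chi_k$ falls to zero within closed subsectors of $D_k'$ and $D'_{k+1}$. Let $U_k$ be a minimizing connection from $b_k$ to $b_{k+1}$. Fix a Lipschitz map $u_0$ with $|u_0|\le M$ and
\[
u_0(x)=\sum_k\chi_k(x)U_k(x\cdot\tau_k^\perp)\qquad(|x|\ge1).
\]
Up to an exponentially decaying error, $e(u_0)$ is the sum of the densities $e(U_k)(x\cdot\tau_k^\perp)\mathbf 1_{\{x\cdot\tau_k>0\}}$. Hence $J(u_0,B_t)=\Sigma t+o(t)$, and by balancing
\begin{equation}\label{upper}
J(u_0,B(z,t))\le\sum_k\sigma_k(t+z\cdot\tau_k)+C=\Sigma t+C\qquad(|z|\le t).
\end{equation}

Fix $\Theta\in C_c^\infty(B_M;\R^{\#A})$ that is constant on each $B(a,\delta_0)$ and satisfies $|\Theta(a)-\Theta(b)|=1$ for distinct wells. Let $X_R=u_0+H^1_0(B_R;\R^m)$, its elements being extended by $u_0$. On $X_R$ set
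\[
P(u)=\int|\Theta(u)-\Theta(u_0)|^2dx,\qquad F_R(u)=J(u,B_R)-J(u_0,B_R)+\frac{P(u)}R .
\]
Then
\begin{equation}\label{mono}
X_{R'}\subset X_R\quad\text{and}\quad F_R\le F_{R'}\ \text{ on }X_{R'}\qquad(R'\le R).
\end{equation}
The functional $F_R$ is $C^1$ and coercive, and its gradient is a compact perturbation of the identity. So it satisfies the Palais--Smale condition.

The \emph{diffuse interface} of $u$ is $I(u)=\{\dist(u,A)\ge\delta_0\}$. For $0\le\lambda\le1$ we call $u$ a \emph{$\lambda$-solution} if
\[
|u|\le M,\qquad|\Delta u-W_u(u)|\le\lambda\mathbf 1_{I(u)}.
\]
For large $R$, critical points of $F_R$ are $(C/R)$-solutions in $B_R$. Here $|u|\le M$ follows from (H1) and the maximum principle for $|u|^2$.

\begin{lemma}\label{basic}
Let $u$ be a $\lambda$-solution. Whenever the balls involved lie in its domain, the following hold.
\begin{enumerate}
\item[(i)] $u$ is bounded in $C^{1,1/2}$ on the inner half of every unit ball. If $\dist(u(x),A)\ge\delta_0/2$, then $\int_{B(x,1)}W(u)\ge1/C$.
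\item[(ii)] If $L\ge1$ and $B(x,L)\cap I(u)=\varnothing$, then $e(u)(x)\le Ce^{-L/C}\int_{B(x,L)}W(u)$.
\item[(iii)] $e(u)(x)\le C\int_{B(x,2)}W(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from interior estimates. In (ii), $u$ solves \eqref{eq} and stays near one well $a$, so $g=|u-a|^2$ satisfies $\Delta g\ge g/C$. The mean of $g$ on $\partial B(y,r)$ is therefore at least $C^{-1}e^{r/C}g(y)$. This bounds $g$ on $B(x,1/2)$, and the interior gradient estimate gives (ii). For (iii), use (i) if $B(x,1)$ meets $I(u)$, and (ii) otherwise.
\end{proof}

Finally, the stress-energy tensor $T_{\alpha\beta}(u)=e(u)\delta_{\alpha\beta}-\partial_\alpha u\cdot\partial_\beta u$ (see \cite{AFS}) of a $\lambda$-solution satisfies, at distance at least $1$ from the boundary,
\begin{equation}\label{stress}
\tr T=2W(u),\qquad|T|\le Ce(u),\qquad|\dv T|\le C\lambda W(u).
\end{equation}

\section{Min-max critical points of $F_R$}\label{s3}
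Let $V_\delta$ be the open $\delta$-neighborhood of $Y_\eta$ in $L^2(B_1)$.

\begin{lemma}\label{transfer}
Given $n\ge0$ and $\eta,\omega>0$, there is $\delta>0$ with the following property. If $K$ is a finite simplicial complex of dimension at most $n$ and $g:K\to V_\delta$ is continuous, then there are $R_0$ and maps $\gamma_R:K\to X_R$, $R\ge R_0$, such that $(y,R)\mapsto\gamma_R(y)-u_0$ is continuous into $H^1(\R^2)$ and
\[
F_R(\gamma_R(y))\le-(\eta-\omega)R,\qquad\|\gamma_R(y)(R\,\cdot)-g(y)\|_{L^2(B_1)}\le\omega .
\]
\end{lemma}

\begin{proof}
\step1{Patchworks.} A \emph{patchwork} $\pi$ assigns an oblique partition to each cell of a finite rectangular grid on $[-2,2]^2$. It defines $w_\pi\in\cP$ by using that partition on that cell. Let $\widetilde\cF$ be defined like $\cF$, except that horizontal and vertical jumps get a fixed weight $\kappa\ge\max\sigma$. The constant $\kappa=\kappa(W)$ is specified in Step 3.

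Subdivide $K$ so that $g$ oscillates by at most $\delta$ on each simplex. For each vertex $z$ choose $w_z\in Y_\eta$ within $\delta$ of $g(z)$. For small $\delta$, adjacent vertices then satisfy $d(w_z,w_{z'})\le\delta$.

We construct an oblique $p_\Delta$ for each simplex $\Delta$, and patchworks $\pi_y$, $y\in K$. The grids will have a bounded number of lines, and the sets $\{\pi_y=p_\Delta\}$ will depend continuously on $y$ in measure. For a simplex $\Delta$ of dimension at most $i$ we require that, for $y\in\Delta$, $\pi_y$ use only the $p_{\Delta'}$ with $\Delta'\subset\Delta$, and that
\begin{equation}\label{ind}
\widetilde\cF(w_{\pi_y})\le-\eta+\epsilon_i,\qquad d(p_\Delta,w_z)\le\epsilon_i\quad\text{for the vertices $z$ of }\Delta .
\end{equation}
Here $\epsilon_i\ge\delta$ is independent of $K$ and $g$, and tends to $0$ with $\delta$. For $i=0$, Lemma \ref{gamma}(ii) gives this with $\epsilon_0=\delta$ and $\pi_z\equiv p_z$.

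\step2{Interpolation.} Let $\dim\Delta=i+1$ and fix a vertex $z$ of $\Delta$. The sum of $d(p_{\Delta'},w_z)$ over the proper faces $\Delta'$ is at most $\beta=2^{i+3}\epsilon_i$. Thus $d(w_{\pi_y},w_z)\le\beta$ for $y\in\partial\Delta$. Choose an oblique $p=p_\Delta$ that minimizes
\[
\cF+\beta^{-1/2}d(\cdot,w_z)
\]
over $\cP$ up to an error $\delta\le1$. Since $\cF\ge-\Sigma$, we have $d(p,w_z)\le(\Sigma+1)\sqrt\beta$.

Let $E$ be the closed polygonal set on which the partitions $p_{\Delta'}$, $\Delta'\subset\Delta$, do not all agree. Its area is at most $h^2:=\beta+(\Sigma+1)\sqrt\beta$. By Fubini's theorem there are horizontal lines, at most $2h$ apart, each meeting $E$ in length at most $h$. Sweep the resulting strips of the square one at a time, from bottom to top, and each from left to right. The swept regions $G_s$, $0\le s\le1$, grow continuously from the empty set to the square, and $\cH(\partial G_s\cap E)\le4h$.

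View $\Delta$ as the cone over $\partial\Delta$, and let $\pi_{(y,s)}$ equal $p$ on $G_s$ and $\pi_y$ elsewhere. Write $w=w_{\pi_y}$ and $w'=w_{\pi_{(y,s)}}$. Let $p'$ equal $w$ on $G_s$ and $p$ elsewhere. New jumps occur only on $\partial G_s\cap E$, so
\[
\widetilde\cF(w')+\cF(p')\le\widetilde\cF(w)+\cF(p)+8\kappa h .
\]
Also $d(p',w_z)\le d(p,w_z)+\beta$, so the choice of $p$ gives $\cF(p')\ge\cF(p)-\sqrt\beta-\delta$. Hence $\widetilde\cF(w')\le\widetilde\cF(w)+8\kappa h+\sqrt\beta+\delta$. This proves \eqref{ind} for $i+1$.

\step3{Diffuse maps.} For each of the finitely many $p=p_\Delta$, define $p^R$ by modifying $p(\cdot/R)$ as follows. Across each edge insert a fixed Lipschitz profile of finite width, whose action exceeds the tension by at most $\omega'$. In a disk of fixed radius about each vertex use a fixed Lipschitz extension. For large $R$ these pieces move by translations as $R$ varies, so $p^R$ is continuous in $R$ in $H^1_{loc}$.

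Let $\varrho$ be a mollifier supported in the unit disk. On $B_{R-1}$ set
\[
\gamma_R(y)=\sum_p\big(\varrho*\mathbf 1_{R\{\pi_y=p\}}\big)\,p^R,
\]
and interpolate linearly with $u_0$ on $B_R\setminus B_{R-1}$. This has the required continuity. The energy in the annulus is $O(1)$.

At distance more than $1$ from the dilated grid lines, $\gamma_R(y)$ equals one of the $p^R$. All edges of the $p$'s are transversal to the grid. Hence, in the unit neighborhood of the grid and outside a set of area $O(1)$, the map $\gamma_R(y)$ equals $\varrho*w_{\pi_y}(\cdot/R)$. There its energy is at most $\kappa(W)$ times the length of the horizontal and vertical jumps, plus $O(1)$. This fixes $\kappa$.

Uniformly in $y$, the rescaled maps converge to $w_{\pi_y}$ in $L^2(B_1)$. If $\omega'$ is small enough we also get $F_R(\gamma_R(y))/R\le\widetilde\cF(w_{\pi_y})+\omega/2$ for large $R$. By \eqref{ind}, the lemma follows for small $\delta$.
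\end{proof}

\begin{proposition}\label{minmax}
If $\eta>0$ and $Y_\eta$ is not acyclic, then there is a constant $E_\eta\ge1$ such that, for arbitrarily large $R$, $F_R$ has a critical point with
\[
F_R(u)\le E_\eta,\qquad P(u)\le6\eta R^2 .
\]
\end{proposition}

\begin{proof}
\step1{The family.} Suppose first that $Y_\eta\ne\varnothing$. Its \v Cech cohomology is the direct limit of the singular cohomology of its neighborhoods. So, over some field, there are $n$, $\alpha>0$ and a class in $\widetilde H^n(V_\alpha)$ whose restriction to every smaller $V_\delta$ is nonzero. A cycle on which this restriction does not vanish gives a finite complex $K$ of dimension at most $n$ and a map $g:K\to V_\delta$ that is not null-homotopic in $V_\alpha$.

By compactness, choose $0<\omega<\min\{\eta,\alpha\}/2$ with $Y_{\eta-2\omega}\subset V_\alpha$. Take $\delta<\alpha/2$ as in Lemma \ref{transfer}, and then $K$, $g$ and $\gamma_R$. The rescaled family $\gamma_R$ is linearly homotopic to $g$ in $V_\alpha$.

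If $Y_\eta=\varnothing$, take $K=V_\alpha=\varnothing$ and choose $\omega$ with $Y_{\eta-2\omega}=\varnothing$. The cone over $K$ is then a point.

Let $c(R)$ be the infimum of $\max F_R\circ H$ over all continuous maps $H$ from the cone over $K$ to $X_R$ that extend $\gamma_R$. It is finite because $X_R$ is affine. By Lemma \ref{gamma}(i) on $B_2$ and \eqref{upper}, after increasing $R_0$, every $u\in X_R$ with $F_R(u)\le-(\eta-2\omega)R$ has $u(R\,\cdot)\in V_\alpha$. Hence
\begin{equation}\label{level}
c(R)\ge-(\eta-2\omega)R\qquad(R\ge R_0).
\end{equation}

\step2{Monotonicity.} Let $R_0\le R'<R$. An admissible map for $R'$ becomes admissible for $R$ when we attach the cylinder $\{\gamma_s\}_{R'\le s\le R}$. By \eqref{mono} and \eqref{level}, on this cylinder
\begin{equation}\label{cyl}
F_R\le-(\eta-\omega)R'<c(R').
\end{equation}
So $c$ is nonincreasing, and $c(R)\le E_\eta:=\max\{1,c(R_0)\}$. By \eqref{level}, there are arbitrarily large $R$ at which $c$ is differentiable and $c'(R)>-2\eta$. Fix one of them.

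\step3{The critical point.} Let $h>0$ be small, $R'=R-h$ and $\epsilon=3\eta h$. Choose an admissible map for $R'$ on which $F_{R'}\le c(R)+\epsilon$, and attach the cylinder. By \eqref{level} and \eqref{cyl}, $F_R<c(R)-2\epsilon$ on the cylinder. Let $Z_h$ be the part of the image where $F_R\ge c(R)-\epsilon$. On $Z_h$,
\[
\Big(\frac1{R'}-\frac1R\Big)P\le2\epsilon,\qquad\text{so}\qquad P\le6\eta R^2 .
\]
There is $u_h$ within distance $2\sqrt h$ of $Z_h$ with $|F_R(u_h)-c(R)|\le2\epsilon$ and $\|F_R'(u_h)\|\le8\epsilon/\sqrt h$. Otherwise the deformation lemma \cite[Lemma 2.3]{Willem} would push $Z_h$ into $\{F_R\le c(R)-\epsilon\}$, without increasing $F_R$ or moving $\gamma_R$, against the definition of $c(R)$. Let $h\to0$ and use the Palais--Smale condition.
\end{proof}

\section{Limits of the transition layer}\label{s4}
For exact solutions, the next lemma and part (i) of the next proposition are due to Bethuel \cite{Bethuel}.

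\begin{lemma}\label{clear}
There are $\eta_*,r_*>0$ such that, if $u$ is a $\lambda$-solution in $B_r$ with $r\ge r_*$, $\lambda r\le\eta_*$ and $J(u,B_r)\le\eta_*r$, then $0\notin I(u)$.
\end{lemma}
\begin{proof}
Fix a large $L$. If $r_*$ is large, $B_{0.9r}\setminus B_{0.6r}$ contains at least $r/(10L)$ disjoint concentric rings of width $2L$. By Lemma \ref{basic}(i), at most $C\eta_*r$ of them meet $I(u)$. If $\eta_*L$ is small, some ring therefore misses $I(u)$ and has energy at most $CLJ(u,B_r)/r$. On its middle circle $\partial B_s$, Lemma \ref{basic}(ii) gives
\[
s\int_{\partial B_s}e(u)\le CL^2e^{-L/C}J(u,B_r).
\]
Integrate $\dv(Tx)$ over $B_s$. With \eqref{stress} and Lemma \ref{basic}(iii) this yields
\[
J(u,B_{r/2})\le C\int_{B_s}W(u)\le C\big(L^2e^{-L/C}+\lambda r\big)J(u,B_r)\le\tfrac12J(u,B_r),
\]
for $L$ large and $\eta_*$ small. Iterating until the radius falls below $r_*$, we get $J(u,B_1)\le\eta_*r_*$. For small $\eta_*$, Lemma \ref{basic}(i) concludes the proof.
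\end{proof}

\begin{proposition}\label{limit}
Let $u_j$ be $\lambda_j$-solutions in $B_{\rho_j}$, with $t_j\to\infty$, $\rho_j/t_j\to\infty$ and $\lambda_jt_j\to0$. Assume that $J(u_j,B_{st_j})=O(t_j)$ for each $s$. Along a subsequence let
\[
t_j\,e(u_j)(t_jx)\,dx\rightharpoonup\mu,\qquad t_j\,T(u_j)(t_jx)\,dx\rightharpoonup T,\qquad S=\operatorname{spt}\mu .
\]
\begin{enumerate}
\item[(i)] Along a further subsequence, $u_j(t_j\cdot)$ converges locally uniformly off $S$ to some $w\in BV_{loc}(\R^2;A)$. The set $S$ is rectifiable, and
\[
T=\theta\,\tau\otimes\tau\,\cH|_S=\cof\nabla^2\psi,\qquad\Delta\psi\le\mu,
\]
where $\tau$ is the tangent to $S$, $\theta>0$, and $\psi$ is convex.
\item[(ii)] If $\Delta\psi=\mu$, then $(S,\theta,w)$ is a network.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Lemmas \ref{clear}, \ref{basic}(ii) and \ref{gamma}(i) give the convergence to $w$. The first two also give $\mu(\overline B(x,r))\ge\eta_*r/2$ for $x\in S$. Hence $S$ has locally finite length. By \eqref{stress} and Lemma \ref{basic}(iii), we have $\dv T=0$ and $|T|\le C\mu\le C\tr T$.

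Suppose that $S'\subset S$ is compact and relatively open. Test $\dv T=0$ with a vector field that equals $x$ near $S'$ and vanishes near $S\setminus S'$. This gives $\mu(S')=0$, so $S'$ is empty. Thus $(S\cap\overline B_r)\cup\partial B_r$ is connected for each $r$. A continuum of finite length is rectifiable, so $S$ is rectifiable.

Being symmetric and divergence free, $T$ equals $\cof\nabla^2\psi$ with $\nabla\psi\in BV_{loc}$. The derivative of $\nabla\psi$ is concentrated on $S$, so it reduces to its jump part. By symmetry, $\nabla^2\psi=\theta\,\nu\otimes\nu\,\cH|_S$ with $\nu=\tau^\perp$. The lower density bound and $\mu\le C\tr T$ give $\theta>0$ a.e. Finally $T\le\mu\,\mathrm{Id}$ by the definition of $T$, and evaluating on $\tau$ gives $\theta\cH|_S\le\mu$.

(ii) Stationarity is the identity $\dv T=0$. It remains to identify $\theta$. Fix a point of $S$ at which $w$ has traces $w^\pm$ and $T$ blows up to the constant multiple $\theta\,\tau\otimes\tau$ of length on a line. Almost every point is of this kind. Take the line as the $x_1$-axis.

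A diagonal argument gives translates of a subsequence, still called $u_j$, and scales $\ell_j\to\infty$ with $\lambda_j\ell_j\to0$, at which the limit is this line, with weight $\theta$ and phases $w^\pm$. Since $|\partial_1u|^2=e(u)-T_{11}(u)$ and $\mu=\tr T$,
\begin{equation}\label{tang}
\int_{[-2\ell_j,2\ell_j]^2}|\partial_1u_j|^2=o(\ell_j).
\end{equation}
Near $|x_2|=\ell_j$ the energy density is exponentially small. By \eqref{stress}, the function $x_1\mapsto\int_{-\ell_j}^{\ell_j}T_{11}(u_j)\,dx_2$ therefore has oscillation $o(1)$ on $[-\ell_j,\ell_j]$. Its mean tends to $\theta$, so it tends to $\theta$ uniformly.

By \eqref{tang} and averaging, we can translate in $x_1$ by at most $\ell_j/2$ so that the integral of $|\partial_1u_j|^2$ over $[-L,L]\times[-2\ell_j,2\ell_j]$ tends to zero for each fixed $L$. On $Q_L=[-L,L]\times[-\ell_j,\ell_j]$ we then have
\begin{equation}\label{strip}
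J(u_j,Q_L)\to2L\theta,\qquad\sup_{Q_L}|u_j(x_1,x_2)-u_j(0,x_2)|\to0 .
\end{equation}
The second limit uses the gradient bound.

Let $Z_j=\{y\in[-\ell_j,\ell_j]:\dist(u_j(0,y),A)\ge\delta_0/2\}$. By \eqref{strip} and Lemma \ref{basic}(i), it is covered by a bounded number of unit intervals. Along a subsequence, it lies within bounded distance of points $y_j^1<\dots<y_j^n$ of $Z_j$ whose mutual distances diverge. The translates of $u_j$ centered at $(0,y_j^i)$ converge in $C^1_{loc}$ to connections $U^i(x_2)$. Between two consecutive clusters $u_j(0,\cdot)$ stays near a single well, so these connections form a chain from $w^-$ to $w^+$.

By \eqref{strip} and Lemma \ref{basic}(ii), the energy in $Q_1\cap\{\dist(x_2,Z_j)>L\}$ is at most $C\theta L^3e^{-L/C}+o(1)$. Letting $L\to\infty$, we find that $\theta$ is the sum of the actions of the $U^i$.
\end{proof}

\section{Localization of the junction}\label{s5}
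Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ on $[0,2]$ and $\zeta=1$ on $[3,\infty)$. Put $\zeta_t(x)=\zeta(|x|/t)$. The force carried by the $k$-th leg at scale $t$ is
\[
\Phi_k(u,t)=\int\chi_k\,T(u)\nabla\zeta_t\,dx .
\]
We say that $u$ is \emph{separated on $(r,\rho)$} if $|u-b_k|<\delta_0$ on $D_k'\cap\{r<|x|<\rho\}$ for all $k$. Suppose that $1\le t\le t'$ and that $u$ is a $\lambda$-solution in $B_{4t'}$, separated on $(t,4t')$. Testing $\dv T$ with $\chi_k(\zeta_t-\zeta_{t'})$, and using Lemma \ref{basic}(ii) on the support of $\nabla\chi_k$, gives
\begin{equation}\label{flux}
|\Phi_k(u,t)-\Phi_k(u,t')|\le Ce^{-t/C}+C\lambda J(u,B_{3t'}).
\end{equation}
For the rest of this section $w_0$ is nonresonant.

\begin{lemma}\label{rigid}
In the setting of Proposition \ref{limit}, suppose that $u_j$ is separated on $(r_j,\rho_j)$ with $r_j\le t_j$, and that
\[
J(u_j,B_{st_j})\le(\Sigma s+o(1))t_j\ \text{ for }s\ge2,\qquad\Phi_k(u_j,t_j)\to\sigma_k\tau_k\ \text{ for all }k.
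\]
Then $w=w_0(\cdot-\xi)$ and $\mu=\mu_w$ for some $\xi$. If $r_j=o(t_j)$, then $\xi=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}(ii), $S$ misses $D_k'\setminus\overline B_1$. So $\nabla\psi$ equals a constant $p_k$ there. Along a circle with outer normal $\nu$, the tangential derivative of $\nabla\psi$ is $(T\nu)^\perp$. The limit of $\Phi_k$ therefore gives
\[
p_{k+1}-p_k=\sigma_k\tau_k^\perp .
\]
The function $h$ equal to $p_k\cdot x$ on $D_k$ is thus convex, with $h=\max_kp_k\cdot x$ and $\Delta h=\mu_{w_0}$. By convexity of $\psi$, we have $\psi\ge h-c_0$ for some constant $c_0$.

Let $f(s)=\int_0^{2\pi}(\psi-h)(se^{i\phi})\,d\phi$, and let $\mu_*=\mu-\Delta\psi\ge0$. For a.e.\ $s\ge2$,
\[
sf'(s)=\Delta\psi(B_s)-\Sigma s\le-\mu_*(B_s).
\]
Since $f$ is bounded below, $\int_2^\infty\mu_*(B_s)\,ds/s<\infty$. Hence $\mu_*=0$, and $(S,\theta,w)$ is a network.

Moreover $f$ is bounded above, so $\psi(s\,\cdot)/s\to h$ in $L^1_{loc}$ as $s\to\infty$. Thus the blow-down of $\mu$ is $\mu_{w_0}$. By the lower density bound, the blow-downs of $S$ converge locally to $\Gamma$. Since $w=b_k$ on $D_k'\setminus\overline B_1$, those of $w$ converge to $w_0$. Nonresonance gives the first assertion, and \eqref{center} gives the second.
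\end{proof}

\begin{proposition}\label{local}
Let $u_j$ be critical points of $F_{R_j}$, where $R_j\to\infty$, such that
\[
P(u_j)=o(R_j^2),\qquad F_{R_j}(u_j)\le E_j,\qquad1\le E_j=o(R_j).
\]
Then $P(u_j)/R_j=O(E_j)$. If the $E_j$ are bounded, then $w_0$ is realized.
\end{proposition}

\begin{proof}
We write $R=R_j$.

\step1{The center.} By Lemma \ref{gamma}(i) and the bound on $P$, the maps $u_j(R\,\cdot)$ converge to $w_0$ in $L^2_{loc}(\R^2)$. By \eqref{upper} and the lower bound in that lemma, their rescaled energy measures converge to $\mu_{w_0}$. Lemmas \ref{clear} and \ref{basic}(ii), applied on balls of radius $sR$ with $s$ small, show that
\begin{equation}\label{macro}
u_j(R\,\cdot)\to w_0\quad\text{locally uniformly in }B_1\setminus\Gamma .
\end{equation}
For $|z|\le R/4$, let $r_j(z)$ be the least $r\in[1,R/2]$ such that $u_j(z+\cdot)$ is separated on $(r,R/2)$. Choose $z_j$ with
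\[
r_j:=r_j(z_j)\le2\inf_zr_j(z),
\]
and put $v_j=u_j(z_j+\cdot)$. By \eqref{macro}, $r_j=o(R)$. Then \eqref{center} gives $z_j=o(R)$.

\step2{The sharp energy bound.} We claim that, for large $j$ and $2r_j\le t\le2R$,
\begin{equation}\label{sharp}
J(v_j,B_t)+\frac12\int_{B_{2R}\setminus B_t}|\partial_rv_j|^2+\frac{P(u_j)}R\le\Sigma t+E_j+C .
\end{equation}
Let $a(s)=\int_{\partial B_s}(e(v_j)-\frac12|\partial_rv_j|^2)$ be the action on $\partial B_s$. If each arc $D_k'\cap\partial B_s$ contains a point where $|v_j-b_k|^2\le\epsilon$, then $a(s)\ge\Sigma-C\epsilon$, by the definition of the tensions. For $2r_j\le s\le R/4$, Lemma \ref{basic}(ii) on the bisectors of the sectors therefore gives $a(s)\ge\Sigma-Ce^{-s/C}$.

Now let $R/4\le s\le2R$. The energy in $D_k'\cap(B_{2R}\setminus B_{R/4})$ is $o(R)$. By \eqref{macro}, $v_j\to b_k$ uniformly at the inner ends of the radial segments of this region. Leaving $B(b_k,\delta_0)$ along such a segment costs a fixed amount of action. So $|v_j-b_k|<\delta_0$ along at least half of the segments. On each circle there is thus a subset of $D_k'$ of length at least $R/C$ on which $W(v_j)\ge|v_j-b_k|^2/C$. Either $a(s)\ge\Sigma$, or each of these subsets contains a point where $|v_j-b_k|^2\le C/R$. In both cases $a(s)\ge\Sigma-C/R$.

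It follows that $\int_t^{2R}a(s)\,ds\ge\Sigma(2R-t)-C$. On the other hand, $B_R\subset B(z_j,2R)$ and \eqref{upper} give
\[
J(v_j,B_{2R})+P(u_j)/R\le2\Sigma R+E_j+C .
\]
Subtracting proves \eqref{sharp}.

\step3{The forces.} By \eqref{sharp} with $t=2r_j$, the integral of $|\partial_rv_j|^2$ over $B_{2R}\setminus B_{2r_j}$ is $o(R)$. For $\nu=x/|x|$ we have $|T\nu-e\,\nu|\le|\nabla v_j||\partial_rv_j|$. The convergence of the energy measures therefore gives $\Phi_k(v_j,sR)\to\sigma_k\tau_k$ for each fixed $s\in(0,1/8)$. By \eqref{flux} and \eqref{sharp},
\begin{equation}\label{force}
|\Phi_k(v_j,t)-\sigma_k\tau_k|\le Ce^{-t/C}+Cs+o(1)\qquad(r_j\le t\le sR).
\end{equation}

\step4{We have $r_j=O(E_j)$.} Suppose that $r_j/E_j\to\infty$ along a subsequence. By \eqref{sharp} and \eqref{force}, Lemma \ref{rigid} applies to $v_j$ at all scales $t_j$ with $r_j\le t_j=o(R)$. At the scale $r_j$ it gives, along a subsequence, a limit $w_0(\cdot-\xi)$.

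By the choice of $z_j$, we have $r_j(z_j+r_j\xi)\ge r_j/2$. So, along a subsequence, there are $k$ and $x_j\in D_k'$ with
\[
r_j/4<|x_j|<R/2,\qquad|v_j(r_j\xi+x_j)-b_k|\ge\delta_0 .
\]
We may assume that one of three cases occurs. If $|x_j|/r_j$ is bounded, we contradict the locally uniform convergence to $w_0(\cdot-\xi)$ off $\xi+\Gamma$. If $r_j\ll|x_j|\ll R$, we contradict Lemma \ref{rigid} at the scale $|x_j|$, where the limit is $w_0$. If $|x_j|/R$ is bounded below, we contradict \eqref{macro}.

Hence $r_j=O(E_j)$, and \eqref{sharp} with $t=2r_j$ gives $P(u_j)/R=O(E_j)$.

\step5{The entire solution.} If the $E_j$ are bounded, so are the $r_j$. A subsequence of $v_j$ converges in $C^1_{loc}$ to a solution $u$ of \eqref{eq} with $|u|\le M$. For some $r$ we have $|u-b_k|\le\delta_0$ on $D_k'\setminus\overline B_r$. The inequality is strict, because $|u-b_k|^2$ has no positive local maximum there. Passing to the limit in \eqref{sharp} and \eqref{force}, we get
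\[
J(u,B_t)\le\Sigma t+O(1),\qquad\Phi_k(u,t)\to\sigma_k\tau_k\qquad(t\to\infty).
\]
Apply Lemma \ref{rigid} to $u$ at an arbitrary sequence of scales tending to infinity. It shows that $u(t\,\cdot)\to w_0$ locally uniformly off $\Gamma$, and that $J(u,B_t)/t\to\Sigma$. Lemma \ref{basic}(ii) gives the exponential convergence.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{saddle} and \ref{Njunction}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\eta_j\to0$ with $Y_{\eta_j}$ not acyclic. For each $j$, Proposition \ref{minmax} gives a sequence of critical points with $R\to\infty$, $F_R\le E_{\eta_j}$ and $P\le6\eta_jR^2$. If $\liminf P/R^2=0$ along one of these sequences, then $w_0$ is realized by Proposition \ref{local}.

Otherwise we can choose a member $u_j$ of the $j$-th sequence with $R_j\ge j$ and $P(u_j)/R_j\ge jE_{\eta_j}$. Then $P(u_j)=o(R_j^2)$ and $E_{\eta_j}=o(R_j)$. This contradicts the first assertion of Proposition \ref{local}.
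\end{proof}

To verify nonresonance we reduce to finite networks. The next lemma is a version of the structure theorem of Allard and Almgren \cite{AA} that includes the point at infinity.

\begin{lemma}\label{finite}
Suppose that the set of actions has no accumulation point below $\Sigma/2$. Let $(S,\theta,w)$ be a network that is asymptotic to $w_0$ and is not a translate of it. Then $S$ consists of finitely many segments and exactly $N$ half-lines, with $\theta$ constant on each. The half-lines have directions $\tau_k$ and weights $\sigma_k$. The total weight at each vertex is less than $\Sigma$.
\end{lemma}

\begin{proof}
By the monotonicity formula, the mass in $B(x,r)$ divided by $r$ is nondecreasing in $r$, with limit $\Sigma$ at infinity. Its limit at $r=0$ is less than $\Sigma$. Otherwise the network would be a cone with vertex $x$, hence a translate of $w_0$.

Write $\theta\,\tau\otimes\tau\,\cH|_S=\cof\nabla^2\psi$ with $\psi$ convex. The tangent cone at $x$ is unique, being given by the directional derivative of $\psi$. Since $\theta$ is bounded below, this cone consists of finitely many half-lines, and near $x$ the set $S$ lies in disjoint thin sectors about them. By balancing, each has weight less than $\Sigma/2$. The same description holds near infinity.

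Consider one such sector, about the positive $x_1$-axis, with limiting weight $\theta_0$. For a.e.\ $s$, its slice $\{x_1=s\}$ meets $S$ in finitely many points, with weights $\theta_i$ and tangents $\tau^i$ oriented by $\tau^i\cdot e_1>0$. By stationarity $\sum\theta_i\tau^i$ is independent of $s$, so it equals $\theta_0e_1$. Thus $\sum\theta_i\ge\theta_0$. By the coarea formula, the mean of $\sum\theta_i$ over $[r,2r]$ tends to $\theta_0$ as $r\to0$, respectively $r\to\infty$.

Finite sums of actions do not accumulate at $\theta_0$. Hence, for all such $r$ sufficiently small or large, $\sum\theta_i=\theta_0$ on a subset of $[r,2r]$ of positive measure. On those slices every $\tau^i$ equals $e_1$. Testing stationarity with $x_2e_2$ between two of them gives $\int\theta(\tau\cdot e_2)^2d\cH=0$. So the network consists there of horizontal lines of constant weight.

Near $x$, only the axis can remain in the sector. Near infinity we get finitely many parallel half-lines, whose chains combine to a chain from $b_k$ to $b_{k+1}$ of total action $\sigma_k$. By (H2), this chain is a single connection. Compactness completes the proof.
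\end{proof}

For such a network let $p_f$ be the value of $\nabla\psi$ on the face $f$. The faces are convex and contain no line, so $S$ is connected. If an edge $e$ has unit normal $\nu_e$ pointing from $f$ to $f'$, then
\begin{equation}\label{dual}
p_{f'}-p_f=\theta_e\nu_e .
\end{equation}
For a function $q$ on the faces put $q_e=q_{f'}-q_f$, and let $\ell_e$ be the length of a bounded edge. The outer normal of a bounded polygon has zero integral. Hence
\begin{equation}\label{equil}
\sum_{e\text{ bounded}}\ell_e\,q_e\,\nu_e=0\quad\text{if $q$ is real and vanishes on the unbounded faces.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{saddle}]
Here $\Sigma=4\sigma$.

\step1{The cross is essential.} Let $\mathcal G$ be the set of $g\in BV_{loc}(\R^2;\{-1,0,1\})$ that equal $\mathbf 1_{D_3}-\mathbf 1_{D_1}$ outside $B_1$. Define $\mathcal G'$ in the same way with $\mathbf 1_{D_4}-\mathbf 1_{D_2}$. Let $\vee$ denote the supremum of measures.

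For $g\in\mathcal G$ and $g'\in\mathcal G'$, put $h_\pm=(g\pm g')/2$. All these functions have pure jump derivatives, so $|Dh_+|+|Dh_-|=|Dg|\vee|Dg'|$. Outside $B_1$, each of $h_\pm$ takes the values $\pm\frac12$ on the two sides of a line through the origin. Slicing perpendicularly to that line gives $|Dh_\pm|(\overline B_1)\ge2$. Thus
\begin{equation}\label{cut}
(|Dg|\vee|Dg'|)(\overline B_1)\ge4 .
\end{equation}

We claim that for every $w\in\cP$ there is $g\in\mathcal G\cup\mathcal G'$ with $\sigma|Dg|\le\mu_w$. By Lemma \ref{gamma}(ii) and compactness in $BV$, we may assume that $w$ is polygonal. Let $\Omega_k$ be the component of the interior of $\{w=b_k\}$ that contains $D_k\setminus\overline B_1$. Say that two components are linked if they coincide or share an edge.

The pairs $\Omega_1,\Omega_3$ and $\Omega_2,\Omega_4$ cannot both be linked. Otherwise the interiors of $\{w\in\{b_1,b_3\}\}$ and $\{w\in\{b_2,b_4\}\}$, which are disjoint, would contain paths that must cross. If $\Omega_1,\Omega_3$ are not linked, take $g=\mathbf 1_{\Omega_3}-\mathbf 1_{\Omega_1}$. The other case is symmetric, and the claim follows.

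Let $Z$ be the set of $w\in Y_\eta$ such that $(\mu_w\vee\sigma|Dg|)(\overline B_1)\le\Sigma-\eta$ for some $g\in\mathcal G$. Define $Z'$ with $\mathcal G'$. Both sets are closed, by compactness in $BV$ and lower semicontinuity of $\mu_w$ and $|Dg|$ on open sets. By the claim they cover $Y_\eta$.

They are also disjoint. Let $w\in Z\cap Z'$, and suppose for instance that the claim provides $g\in\mathcal G$. Take $g'$ from the definition of $Z'$. Then $\sigma(|Dg|\vee|Dg'|)\le\mu_w\vee\sigma|Dg'|$, which contradicts \eqref{cut}.

Finally, the cross can be shortened by pulling $D_1$ and $D_3$ apart. If $b_2=b_4$, cut off their tips. If $b_2\ne b_4$, move each tip a distance $t$ along its bisector and join the tips by a segment. The length changes by $2t(1-2\cos(\varphi/2))+O(t^2)<0$. Dilating this partition by a small factor makes $\cF$ negative, since length scales linearly and $d$ quadratically. The result lies in $Z$ for small $\eta$. In the same way $Z'\ne\varnothing$. So $Y_\eta$ is disconnected for all small $\eta$.

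\step2{Nonresonance in case {\rm a}.} We use a stress energy, as in rigidity theory \cite{Connelly}. The \emph{type} of a network from Lemma \ref{finite} consists of its adjacency graph of faces, the four marked unbounded faces, and the edge weights. Each weight is a sum of actions below $2\sigma$, so there are countably many types. We show that each type occurs for at most two angles.

By \eqref{dual}, after a rotation and the subtraction of a linear function from $\psi$, the gradients on the unbounded faces are $(\pm\sqrt s,0)$ and $(0,\pm\sqrt{\sigma^2-s})$. Here $s\in(0,\sigma^2)$ determines $\varphi$. Write $p_f=(\sqrt s\,X_f,\sqrt{\sigma^2-s}\,Y_f)$. On the unbounded faces $X$ and $Y$ do not depend on $s$, and on each edge
\begin{equation}\label{edge}
sX_e^2+(\sigma^2-s)Y_e^2=\theta_e^2 .
\end{equation}
Let $Q(q)=\sum_{e\text{ bounded}}(\ell_e/\theta_e)q_e^2$. By \eqref{dual} and \eqref{equil}, $X$ and $Y$ are the unique minimizers of $Q$ with their values on the unbounded faces.

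Let $X',Y'$ come from a network of the same type with parameter $s'$. Summing \eqref{edge} for both networks, with the coefficients of $Q$, gives
\begin{align*}
sQ(X)+(\sigma^2-s)Q(Y)&=s'Q(X')+(\sigma^2-s')Q(Y')\\
&\ge s'Q(X)+(\sigma^2-s')Q(Y).
\end{align*}
So $(s-s')(Q(X)-Q(Y))\ge0$.

Suppose that the type occurs for three parameters, and let $s$ be the middle one. Then $Q(X)=Q(Y)$ and equality holds above, so $X'=X$ and $Y'=Y$. Comparing \eqref{edge} for $s$ and $s'$ gives $X_e^2=Y_e^2$. Thus every edge is parallel to one of the two lines of the cross. By balancing, the network is a union of complete lines. It has four ends, so it is a translate of the cross, a contradiction.

\step3{Nonresonance in case {\rm b}.} In a network from Lemma \ref{finite}, balancing shows that each edge has weight less than $2\sigma$. It therefore carries a single minimizing connection. So every vertex is a triple junction with angles $2\pi/3$ and three distinct phases. There is at least one vertex, so $W$ has at least three wells. By connectedness, all angles between edges are multiples of $\pi/3$, and $\varphi\in\{\pi/3,2\pi/3\}$.

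In both cases Theorem \ref{main} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Njunction}]
Here $\Sigma=N\sigma$.

\step1{The cone is essential.} Rotating the plane by $2\pi/N$ and replacing each $a_i$ by $a_{i+1}$ defines a continuous action of $\mathbb Z_N$ on $\cP$. Since the tensions are cyclic, it preserves $\cF$.

Let $w$ be a fixed point. On a.e.\ circle about the origin, $w$ passes from some $a_i$ to $a_{i+1}$ along a.e.\ arc of angle $2\pi/N$. By the triangle inequality, the jumps on the circle have total weight at least $N\sigma$. The coarea formula gives $\mu_w(\overline B_1)\ge N\sigma$, so $\cF(w)\ge0$. Thus $Y_\eta$ contains no fixed point.

Let $p$ be the prime dividing $N$. By Smith's theorem \cite[Chapter III, \S7]{Bredon}, a finite $p$-group acting on a compact Hausdorff space with the mod $p$ \v Cech cohomology of a point has a fixed point. Hence $Y_\eta$ is not acyclic for any $\eta>0$.

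\step2{Nonresonance in case {\rm a}.} Consider a network from Lemma \ref{finite}. Its weights have the form
\[
\theta_e/\sigma=n_{e,0}+\sum_{i\ge1}n_{e,i}\alpha_i,
\]
with nonnegative integers $n_{e,i}$. After a rotation and the subtraction of a linear function, the vectors $p_f/\sigma$ of the unbounded faces have algebraic coordinates.

By algebraic independence there is a derivation $\partial$ of the field $\R$ with $\partial\alpha_i=1$ for all $i$. It vanishes on algebraic numbers. Put $q_f=\partial(p_f/\sigma)$, coordinatewise. Applying $\partial$ to $|p_e/\sigma|^2=(\theta_e/\sigma)^2$ gives $\nu_e\cdot q_e=\sum_{i\ge1}n_{e,i}$. By \eqref{equil}, applied to the coordinates of $q$,
\[
\sum_{e\text{ bounded}}\ell_e\sum_{i\ge1}n_{e,i}=0 .
\]
So every edge carries a chain of $\theta_e/\sigma$ connections between consecutive wells.

Count a step from $a_i$ to $a_{i\pm1}$ as $\pm1$. The sum of the steps counterclockwise around a vertex is a multiple of $N$. When these sums are added over all vertices, the bounded edges cancel and the half-lines contribute $N$. So some vertex has a nonzero sum, and its total weight is at least $N\sigma$. This contradicts Lemma \ref{finite}.

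\step3{Nonresonance in case {\rm b}.} Now all weights are multiples of $\sigma$. Regard the outgoing directions at a vertex, repeated $\theta_e/\sigma$ times, as unit complex numbers. There are at most four of them and their sum is zero. So they form opposite pairs or an equilateral triple, and their fifth powers sum to zero. Adding over the vertices cancels the bounded edges and gives $\sum_k\tau_k^5=0$. But the five numbers $\tau_k^5$ are equal, a contradiction.

Theorem \ref{main} completes the proof.
\end{proof}

\appendix
\section{Proof of Proposition \ref{dense}}
If $m=1$, then (H2) allows only two wells, and there is one connection up to translation and reversal. Let $m\ge2$ and fix $\Lambda$ larger than $\Sigma$ and all tensions. We use a Kupka--Smale argument that preserves the tensions. Connections lie in $B_M$ and are geodesics of the metric $2W|du|^2$. Hence, away from the wells, their crossings and self-crossings are isolated.

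\step1{Preparation.} Choose one minimizing connection for each pair of wells, and raise $W$ slightly off their union. They become the only minimizers. Take a bump function $V_{ab}\ge0$ for each pair, supported away from the wells and meeting only the corresponding connection. As a function of $(t_{ab})$, the tensions of $W+\sum t_{ab}V_{ab}$ are differentiable at $0$, with invertible diagonal derivative. By degree theory, any sufficiently close potential with the same wells can be corrected, with small $t_{ab}$, to have the original tensions.

We may therefore assume that $W$ is smooth near $\overline B_M$, and that near each well, in suitable coordinates,
\[
W=\tfrac12\sum_i\lambda_i^2y_i^2,\qquad0<\lambda_1<\lambda_2\le\dots\le\lambda_m .
\]
Choose again one minimizing connection for each pair. Raise $W$ away from the wells and off these connections, quadratically in the distance along some arc of each. They become unique and nondegenerate.

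Consider small $C^r$ perturbations, with $r$ large, supported in $\overline B_M$ outside fixed small balls about the wells. Those that keep the tensions fixed form a Banach manifold. Its tangent spaces contain all such perturbations that vanish on the minimizing connections.

\step2{Transversality.} The level set $\{\frac12|U'|^2=W(U)>0\}$ has dimension $2m-1$. In it, the stable and unstable manifolds of the wells have dimension $m$. The \emph{fast} orbits, on which $y_1$ vanishes near the well, form submanifolds of dimension $m-1$.

Every connection has a short arc, outside the small balls, that it visits only once and that meets no other minimizing connection. Perturbations supported near this arc and vanishing on it add an arbitrary compactly supported normal forcing to the Jacobi equation. They therefore displace the orbit in all $2m-2$ transversal directions.

By the parametric transversality theorem, for a dense set of perturbations each unstable manifold, and its fast submanifold, meets each stable manifold, and its fast submanifold, transversally. Fix such a potential. Then every connection is isolated. No connection is fast at either end, since a transversal intersection of that kind has dimension less than one and cannot contain an orbit.

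\step3{Finiteness.} Take a sequence of connections of action at most $\Lambda$, either for this potential or for perturbations converging to it and supported outside the small balls. After translations, a subsequence converges to a finite chain of connections.

Suppose that the chain has at least two links. During the passage near an intermediate well, of duration $T_n\to\infty$, we can write
\[
y_i(t)=\alpha_i^ne^{-\lambda_it}+\beta_i^ne^{\lambda_i(t-T_n)},\qquad0\le t\le T_n .
\]
The coefficients converge to those of the incoming and outgoing links. The identity $\frac12|U'|^2=W(U)$ reads $\sum_i\lambda_i^2\alpha_i^n\beta_i^ne^{-\lambda_iT_n}=0$. Multiplying by $e^{\lambda_1T_n}$ gives $\alpha_1^n\beta_1^n\to0$. So one of the two links is fast, which is impossible.

The chain is therefore a single connection. By transversality there are finitely many connections of action at most $\Lambda$, and small perturbations create none besides their continuations. This proves the assertion on equal tensions.

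\step4{Independence.} For each of these connections, up to translation and reversal, take a nonnegative bump function that meets only that connection. By the inverse function theorem, their actions can be prescribed freely near the original values. In the cyclic case, keep the actions equal within each cyclic class of minimizing connections, and otherwise choose them algebraically independent. The hypotheses of Theorem \ref{Njunction}a then hold. \qed

\end{document}
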